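\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}

\newcommand{\U}{\mathrm{U}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ft}{\mathfrak t}
\renewcommand{\theenumi}{\roman{enumi}}

\theoremstyle{plain}
\newtheorem*{PropositionA}{Proposition A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem*{CorollaryD}{Corollary D}
\newtheorem*{PropositionE}{Proposition E}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

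\title[Almost representations without measurability]{Almost representations of amenable locally compact groups without measurability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in finite dimensions Kazhdan's stability theorem needs no continuity or measurability
assumption. There is an absolute constant $\eps_0>0$ such that, for $\eps\leq\eps_0$, every map from an
amenable locally compact group to $\U(N)$ which is multiplicative up to $\eps$ in the operator norm lies
within $5\eps$ of a homomorphism. In particular, this solves the Kazhdan--Milman problem for all compact
groups. Shtern had solved it for compact semisimple Lie groups.

It follows that stable commutator length vanishes on every amenable locally compact group.
On a separable Hilbert space of infinite dimension, stability without measurability fails already for $\SO(3)$.
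\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a group and let $\eps>0$. A map $f:G\to\U(N)$ is an \emph{$\eps$-representation} if
\[
\|f(gh)-f(g)f(h)\|\leq\eps\qquad\text{for all }g,h\in G,
\]
where $\|\cdot\|$ is the operator norm. This paper is about the following problem.
\begin{quote}
{\em Suppose that $G$ is a compact group, or more generally an amenable locally compact group,
and that $\eps$ is small. Is every $\eps$-representation of $G$, measurable or not,
uniformly close to a homomorphism?}
\end{quote}
For $G=\Or(n)$ the question was asked by Milman, see \cite{Kazhdan}. For \emph{continuous} maps the answer
is positive. This is due to Grove, Karcher and Ruh \cite{GKR} and de la Harpe and Karoubi \cite{HK} for
compact groups, and to Kazhdan \cite{Kazhdan} for amenable groups. These proofs average $f$ against an invariant
mean. If $f$ is arbitrary, one would need an invariant mean on all bounded functions, and there is none as
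soon as $G$ has a nonabelian free subgroup.

The question for arbitrary maps is called the \emph{Kazhdan--Milman problem} in \cite{Shtern07}, where Shtern
solved it for compact semisimple Lie groups. He went on to treat connected Lie groups \cite{Shtern09} and,
under a weak continuity hypothesis which he calls final precontinuity, connected locally compact groups
\cite{Shtern17}. To our knowledge the problem has remained open for general compact groups, and in particular
for profinite groups. One cannot solve it by approximating $f$ with a measurable map on $G$. This is already
impossible for a discontinuous character of $\mathbb Z_p$, or for the homomorphism
$\SO(3)^{\mathbb N}\to\SO(3)$ given by the limit along a nonprincipal ultrafilter.

All topological groups in this paper are Hausdorff. A \emph{representation} is a homomorphism into a unitary group.
Neither representations nor $\eps$-representations are assumed to be continuous or measurable.
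For maps $f,f'$ defined on a group $H$ we put $\|f-f'\|_H=\sup_{h\in H}\|f(h)-f'(h)\|$.

We begin with a result about arbitrary groups, which turns a rough approximation into a good one.

\begin{PropositionA}
Let $G$ be a group and let $f:G\to\U(N)$ be an $\eps$-representation, with $\eps\leq10^{-3}$.
If there is a representation $\rho_0:G\to\U(N)$ with $\|f-\rho_0\|_G<\frac12$, then there is a representation
$\rho:G\to\U(N)$ with $\|f-\rho\|_G\leq5\eps$. If $f$ takes its values in $\Or(N)$, then $\rho$ can be
chosen with values in $\Or(N)$.
\end{PropositionA}

Thus every group which is Ulam stable in the sense of Burger, Ozawa and Thom \cite{BOT} is stable with a
linear estimate in the sense of \cite{GLMR}. Next we solve the problem for profinite groups.
The proof also covers \emph{pseudofinite} groups, that is, groups which satisfy every first order sentence
that holds in all finite groups.

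\begin{TheoremB}
There is an absolute constant $\eps_0\in(0,10^{-3}]$ with the following property. Let $G$ be a profinite or
pseudofinite group and let $f:G\to\U(N)$ be an $\eps$-representation, with $\eps\leq\eps_0$.
Then there is a representation $\rho:G\to\U(N)$ with virtually abelian image and $\|f-\rho\|_G\leq5\eps$.
\end{TheoremB}

Our main result answers the question above in full. The constant $\eps_0$ is the one from Theorem~B,
so it depends neither on $G$ nor on $N$.

\begin{TheoremC}
Let $G$ be an amenable locally compact group, for instance a compact group, and let $f:G\to\U(N)$ be an
$\eps$-representation, with $\eps\leq\eps_0$. Then there is a representation $\rho:G\to\U(N)$ with
$\|f-\rho\|_G\leq5\eps$.
\end{TheoremC}

In other words, an amenable locally compact group stays Ulam stable when it is given the discrete topology,
although it need not stay amenable. The case $N=1$ has a consequence for \emph{homogeneous quasimorphisms}.
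These are the maps $\varphi:G\to\mathbb R$ for which $|\varphi(gh)-\varphi(g)-\varphi(h)|$ is bounded
and $\varphi(g^n)=n\varphi(g)$ holds for all $n\in\mathbb Z$.

\begin{CorollaryD}
Every homogeneous quasimorphism on an amenable locally compact group $G$ is a homomorphism.
Hence stable commutator length vanishes on $[G,G]$.
\end{CorollaryD}

For continuous quasimorphisms this is well known. Caprace and Fujiwara \cite[Theorem A.1]{CF} showed that
continuity is automatic for those with integer values.

Kazhdan's theorem on continuous maps holds for Hilbert spaces of any dimension. Without continuity, the
construction in \cite{BOT} gives counterexamples for $\Or(3)$ on a nonseparable Hilbert space. We show that
there are separable ones as well. So the restriction to finite dimensions in Theorem~C cannot be relaxed.

\begin{PropositionE}
Let $G$ be $\Or(n)$ or $\SO(n)$, with $n\geq3$. For every $\eps>0$ there is an $\eps$-representation
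$f:G\to\U(\mathcal H)$ on a separable Hilbert space $\mathcal H$ such that $\|f-\rho\|_G>\frac12$ for every
representation $\rho:G\to\U(\mathcal H)$.
\end{PropositionE}

Our method is to attach to $f$ a conjugation invariant length function on $G$, and then to find a possibly
discontinuous homomorphism from $G$ to a compact group which controls this length. The averaging takes place on
that compact group. For profinite groups we rely on the commutator theorem of Nikolov and Segal \cite{NS},
and through it on the classification of finite simple groups. Nikolov, Schneider and Thom \cite{NST} used
the same theorem to show that compactifications of pseudofinite groups have abelian identity component.
For genuine representations, Theorem~B is essentially due to them.

\section{Averaging}
This section contains Kazhdan's averaging argument \cite{Kazhdan}, in a form which we can use in three
different situations.

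Let $X$ be a $G$-set with a $G$-invariant $\sigma$-algebra, and let $m$ be a $G$-invariant mean on the bounded
measurable functions on $X$. We apply $m$ to matrix valued functions entry by entry. The result lies in the
closed convex hull of the values. A \emph{cocycle} is a map $c:G\times X\to\U(N)$ such that each $c(g,\cdot)$
is measurable and
\[
c(gh,x)=c(g,hx)\,c(h,x)\qquad\text{for all }g,h\in G,\ x\in X.
\]
For an invertible matrix $a$ we put $|a|=(a^*a)^{1/2}$, and we call $a|a|^{-1}$ the \emph{unitary part} of $a$.

\begin{lemma}\label{average}
Let $f:G\to\U(N)$ be a map and let $c$ be a cocycle with $\|c(g,x)-f(g)\|\leq\delta<1$ for all $g$ and $x$.
Then $a(g)=m(c(g,\cdot))$ is invertible. Its unitary part $f_1(g)$ defines an $8\delta^2$-representation $f_1$,
and $\|f_1-f\|_G\leq\delta+2\delta^2$.
\end{lemma}
\begin{proof}
We have $\|a(g)-f(g)\|\leq\delta$. So $a(g)$ is invertible and $\|c(g,x)-a(g)\|\leq2\delta$.
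Expanding the products and using the invariance of $m$, we find
\begin{align*}
a(gh)-a(g)a(h)&=m_x\bigl((c(g,hx)-f(g))\,(c(h,x)-a(h))\bigr),\\
1-a(g)^*a(g)&=m_x\bigl((c(g,x)-f(g))^*\,(c(g,x)-a(g))\bigr).
\end{align*}
Both right-hand sides have norm at most $2\delta^2$. Since $1-|a|=(1-a^*a)(1+|a|)^{-1}$, the second identity
gives $\|f_1(g)-a(g)\|\leq2\delta^2$. The matrices $a(g)$ are contractions, so the first identity now gives
$\|f_1(gh)-f_1(g)f_1(h)\|\leq2\delta^2+3\cdot2\delta^2$.
\end{proof}

\begin{proposition}[Kazhdan]\label{Kazhdan}
Let $f:G\to\U(N)$ be an $\eps$-representation, with $\eps\leq\frac1{100}$. Suppose that $G$ is amenable as a
discrete group, or that $G$ is compact and $f$ is continuous. Then there is a representation $\rho$ with
$\|f-\rho\|_G\leq2\eps$.
\end{proposition}
\begin{proof}
We apply Lemma~\ref{average} to $X=G$, with an invariant mean or the Haar integral, and to
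$c(g,x)=f(gx)f(x)^{-1}$ and $\delta=\eps$. This yields a $0.08\eps$-representation $f_1$ with
$\|f_1-f\|_G\leq1.02\eps$. In the compact case $f_1$ is again continuous. The iterates of this construction
converge uniformly to a representation $\rho$ with $\|f-\rho\|_G\leq1.02\eps/0.92<2\eps$.
\end{proof}

The next two facts are standard.

\begin{lemma}\label{rigid}
\begin{enumerate}
\item If $u\in\U(N)$ and $\|u^n-1\|\leq1$ for all $n\in\mathbb Z$, then $u=1$.
\item Two representations $\rho,\sigma:G\to\U(N)$ with $\|\rho-\sigma\|_G<1$ are conjugate in $\U(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A nontrivial subgroup of the unit circle contains an element at distance at least $\sqrt3$ from $1$. This gives (i).
For (ii) we integrate $uv^{-1}$ over the compact group of all pairs $(u,v)$ in the closure of
$\{(\rho(g),\sigma(g))\mid g\in G\}$. The integral intertwines $\sigma$ and $\rho$, and its distance from $1$
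is less than $1$. So it is invertible, and its unitary part conjugates $\sigma$ to $\rho$.
\end{proof}

\section{The length function and the proof of Proposition A}
In Sections 3 to 6, the map $f:G\to\U(N)$ is an $\eps$-representation of a group $G$, and $\eps\leq10^{-3}$.
For all $g,h\in G$ the definition gives
\begin{equation}\label{basic}
\begin{gathered}
\|f(1)-1\|\leq\eps,\qquad \|f(g^{-1}h)-1\|\leq\|f(g)-f(h)\|+\eps,\\
\|f(ghg^{-1})-f(g)f(h)f(g)^{-1}\|\leq2\eps.
\end{gathered}
\end{equation}

\begin{definition}
A \emph{model} of $f$ on a subgroup $H\subseteq G$ is a representation $\rho:H\to\U(N)$ with
$\|f-\rho\|_H<\frac12$. If a model exists, we say that $f$ is \emph{tame on $H$}.
\end{definition}

Any two models on $H$ are conjugate, by Lemma~\ref{rigid}(ii). On a solvable subgroup, Proposition~\ref{Kazhdan}
provides a model within $2\eps$ of $f$. We may therefore define the \emph{length} of $g\in G$ by
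\[
\ell(g)=\|\sigma(g)-1\|,\qquad\text{where $\sigma$ is any model of $f$ on $\langle g\rangle$.}
\]
Correcting an almost representation on each cyclic subgroup is also the idea behind Shtern's
pseudorepresentations \cite{Shtern07}.

\begin{lemma}\label{conjugate}
Let $\rho$ be a model on $H$ with $\|f-\rho\|_H\leq5\eps$, and let $g\in G$. Then
$ghg^{-1}\mapsto f(g)\rho(h)f(g)^{-1}$ is a model on $gHg^{-1}$.
If $g$ normalizes $H$, then the representation $h\mapsto\rho(ghg^{-1})$ is conjugate to $\rho$.
\end{lemma}
\begin{proof}
By \eqref{basic}, the first map is within $7\eps$ of $f$. If $g$ normalizes $H$, then this map and $\rho$
are two models on $H$, and hence they are conjugate.
\end{proof}

\begin{lemma}\label{length}
The length function has the following properties.
\begin{enumerate}
\item If $\rho$ is a model on $H$, then $\ell(h)=\|\rho(h)-1\|$ for all $h\in H$.
\item $\bigl|\,\ell(g)-\|f(g)-1\|\,\bigr|\leq2\eps$.
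\item $\ell(h^{-1})=\ell(h)=\ell(ghg^{-1})$.
\item $\ell(g_1\cdots g_n)\leq\ell(g_1)+\dots+\ell(g_n)+4n\eps$.
\item If $\ell(g)=0$, then $\ell$ vanishes on $\langle g\rangle$. If $\ell\leq1$ on a subgroup $H$,
then $\ell$ vanishes on $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Models restrict to models, which gives (i). We get (ii) and (iii) from models within $2\eps$ of $f$ on cyclic
subgroups, together with Lemma~\ref{conjugate}. For (iv) we note that
$\|f(g_1\cdots g_n)-f(g_1)\cdots f(g_n)\|\leq(n-1)\eps$. By (ii), the total error is then at most
$(n-1)\eps+2n\eps+2\eps\leq4n\eps$. Finally, (v) follows from (i), applied to cyclic subgroups, and from
Lemma~\ref{rigid}(i).
\end{proof}

The following criterion is our substitute for measurability.

\begin{lemma}\label{Bohr}
Let $\beta:G\to C$ be a homomorphism to a compact group, let $V\subseteq C$ be an identity neighborhood and
let $0\leq\eta\leq\frac3{100}$. Suppose that $\ell(g)\leq\eta$ whenever $\beta(g)\in V$, and put $\delta=\eta+4\eps$.
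Then there is a representation $\rho$ with $\|f-\rho\|_G\leq\delta+18\delta^2$. In particular, $f$ is tame on $G$.
\end{lemma}
\begin{proof}
We may assume that $\beta(G)$ is dense in $C$. Let $O$ be an open identity neighborhood with $O^{-1}O\subseteq V$.
Finitely many of the sets $\beta(g)O^{-1}$ cover $C$. So there is a map $s:C\to G$, with finitely many values and
with Borel fibers, such that $\beta(s(x))\in xO$ for all $x\in C$. We let $G$ act on $C$ by left translations
through $\beta$, and we consider the cocycle
\[
c(g,x)=f\bigl(s(\beta(g)x)\bigr)\,f\bigl(s(x)\bigr)^{-1}.
\]
Write $s(\beta(g)x)=g\,s(x)\,k$. Then $\beta(k)\in O^{-1}O$, and hence $\|f(k)-1\|\leq\eta+2\eps$.
Since $f(g\,s(x)\,k)$ is within $2\eps$ of $f(g)f(s(x))f(k)$, we obtain $\|c(g,x)-f(g)\|\leq\delta$.

We apply Lemma~\ref{average} with the Haar integral of $C$. In its notation $a=A\circ\beta$, where
\[
A(y)=\int_C f(s(yx))\,f(s(x))^{-1}\,dx\qquad(y\in C).
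\]
The function $A$ is continuous, because translation is continuous on $L^1(C)$. The singular values of $A(y)$ are
at least $1-\delta$ for $y\in\beta(G)$, and hence for all $y\in C$. So the unitary part $F$ of $A$ is continuous,
and $f_1=F\circ\beta$. By density, $F$ is an $8\delta^2$-representation of $C$.
We have $\delta\leq0.034$ and thus $8\delta^2\leq\frac1{100}$.
Proposition~\ref{Kazhdan} gives a representation $\pi$ of $C$ with $\|F-\pi\|_C\leq16\delta^2$.
We take $\rho=\pi\circ\beta$.
\end{proof}

\begin{PropositionA}
Let $G$ be a group and let $f:G\to\U(N)$ be an $\eps$-representation, with $\eps\leq10^{-3}$.
If there is a representation $\rho_0:G\to\U(N)$ with $\|f-\rho_0\|_G<\frac12$, then there is a representation
$\rho:G\to\U(N)$ with $\|f-\rho\|_G\leq5\eps$. If $f$ takes its values in $\Or(N)$, then $\rho$ can be
chosen with values in $\Or(N)$.
\end{PropositionA}
\begin{proof}
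By Lemma~\ref{length}(i), we may use Lemma~\ref{Bohr} with $\beta=\rho_0$, with $\eta=\eps/2$ and with
$V=\{u\in\U(N)\mid\|u-1\|\leq\eta\}$. Then $\delta=4.5\eps$ and $\delta+18\delta^2=4.5\eps+364.5\eps^2\leq5\eps$.
The representation $\rho$ is built from the values of $f$ by products, inverses, averages, unitary parts and
limits. All these operations preserve real matrices.
\end{proof}

\section{Passing to larger groups}
We give three ways of deducing that $f$ is tame on $G$.

\begin{lemma}\label{quotient}
Let $q:\tilde G\to G$ be a surjective homomorphism. If $f\circ q$ is tame on $\tilde G$, then $f$ is tame on $G$.
\end{lemma}
\begin{proof}
A model of $f\circ q$ stays within $\frac12+\eps$ of $1$ on $\ker q$. By Lemma~\ref{rigid}(i) it factors through $q$.
\end{proof}

A subgroup $H\subseteq G$ is \emph{coamenable} if there is a $G$-invariant mean on the space of all bounded functions
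on $G/H$. Fournier-Facio and Rangarajan \cite[Proposition 1.5]{FFR} proved by cohomological methods that stability
with a linear estimate passes from a coamenable subgroup of a countable group to the whole group.
We need a version for a single map on an arbitrary group.

\begin{lemma}\label{coamenable}
If $f$ is tame on a coamenable subgroup $H\subseteq G$, then $f$ is tame on $G$.
\end{lemma}
\begin{proof}
By Proposition~A there is a model $\rho$ on $H$ with $\|f-\rho\|_H\leq5\eps$. We choose a section $s:G/H\to G$
and put $h(g,x)=s(gx)^{-1}g\,s(x)\in H$. Then
\[
c(g,x)=f(s(gx))\,\rho(h(g,x))\,f(s(x))^{-1}
\]
is a cocycle. Both $f(s(gx))f(h(g,x))$ and $f(g)f(s(x))$ are within $\eps$ of $f(g\,s(x))$. Therefore
$\|c(g,x)-f(g)\|\leq7\eps$. Since $8(7\eps)^2\leq\eps/2$ and $7\eps+2(7\eps)^2\leq8\eps$,
Lemma~\ref{average} yields an $\eps/2$-representation $f_1$ with $\|f_1-f\|_G\leq8\eps$.

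We repeat this step and obtain $2^{-n}\eps$-representations $f_n$ with $\|f_{n+1}-f_n\|_G\leq8\cdot2^{-n}\eps$.
The step applies to each $f_n$, because $\|f_n-\rho\|_H\leq16\eps+5\eps<\frac12$ shows that $f_n$ is tame on $H$.
The $f_n$ converge uniformly to a representation within $16\eps$ of $f$.
\end{proof}

\begin{lemma}\label{product}
Let $G=AH$, where $A$ is a normal subgroup and $H$ is a subgroup. If $f$ is tame on $A$ and on $H$,
then $f$ is tame on $G$.
\end{lemma}
\begin{proof}
By Proposition~A there are models $\alpha$ on $A$ and $\sigma$ on $H$, both within $5\eps$ of $f$.
Let $E$ be the complex linear span of the matrices $\alpha(a)$, with the inner product $\tr(\xi^*\zeta)$.
For each $h\in H$, Lemma~\ref{conjugate} gives $u_h\in\U(N)$ with $\alpha(hah^{-1})=u_h\alpha(a)u_h^{-1}$
for all $a\in A$. Conjugation by $u_h$ is thus a unitary operator $\tau(h)$ on $E$.
It is determined by the formula $\tau(h)\alpha(a)=\alpha(hah^{-1})$, so $\tau$ is a homomorphism.
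It follows that
\[
\pi(a,h)\xi=\alpha(a)\cdot(\tau(h)\xi)
\]
defines a representation $\pi:A\rtimes H\to\U(E)$.

Let $q:A\rtimes H\to G$ be the surjective homomorphism $(a,h)\mapsto ah$, and let
\[
\beta:A\rtimes H\to\U(E)\times\U(N),\qquad\beta(a,h)=(\pi(a,h),\sigma(h)).
\]
We have $\alpha(a)=\pi(a,h)1$. So there is an identity neighborhood $V$ such that $\beta(a,h)\in V$ implies
$\|\alpha(a)-1\|\leq\eps$ and $\|\sigma(h)-1\|\leq\eps$. In that case $\|f(ah)-1\|\leq13\eps$, and the length of
$(a,h)$ with respect to $f\circ q$ is at most $15\eps$. Now Lemma~\ref{Bohr} shows that $f\circ q$ is tame,
and Lemma~\ref{quotient} finishes the proof.
\end{proof}

\section{The proof of Theorem B}
We need the following special case of the commutator theorem of Nikolov and Segal.

\begin{proposition}[{\cite[Theorems 1.2 and 1.6]{NS}}]\label{NS}
There is an integer $e\geq1$ with the following property. If a finite or profinite group $P$ is topologically
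generated by a symmetric set $Y$ with at most four elements, then every element of $[P,P]$ is a product of at most
$e$ commutators $[h,y]$, with $h\in P$ and $y\in Y$.
\end{proposition}

We put $\kappa=2e$ and
\[
\eps_0=\min\Bigl\{10^{-3},\frac1{8\kappa}\Bigr\}.
\]

\begin{lemma}\label{width}
Let $G$ be profinite or pseudofinite, let $x,y\in G$ and let $H=\langle x,y\rangle$. Then every element of
$[H,H]$ is a product of at most $\kappa$ conjugates in $G$ of the elements $x^{\pm1},y^{\pm1}$.
\end{lemma}
\begin{proof}
If $G$ is finite or profinite, we apply Proposition~\ref{NS} to the closure of $H$.
Now fix a word $w$ in the commutator subgroup of the free group of rank two. The statement that $w(x,y)$ is such a
product for all $x$ and $y$ is a first order sentence. It holds in all finite groups, and hence in all
pseudofinite groups.
\end{proof}

\begin{TheoremB}
Let $G$ be a profinite or pseudofinite group and let $f:G\to\U(N)$ be an $\eps$-representation, with $\eps\leq\eps_0$.
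Then there is a representation $\rho:G\to\U(N)$ with virtually abelian image and $\|f-\rho\|_G\leq5\eps$.
\end{TheoremB}
\begin{proof}
The two sets
\[
K=\{g\in G\mid\ell(g)=0\}\quad\subseteq\quad X=\{g\in G\mid\ell(g)\leq4\eps\}
\]
contain $1$ and are invariant under conjugation.

\smallskip\noindent\emph{Step 1: If $x,y\in X$ and $H=\langle x,y\rangle$, then $[H,H]\subseteq K$.}

By Lemma~\ref{width} and Lemma~\ref{length}(iii) and (iv), every element of $[H,H]$ has length at most
$4\kappa\eps+4\kappa\eps\leq1$. Since $[H,H]$ is a subgroup, Lemma~\ref{length}(v) applies.

\smallskip\noindent\emph{Step 2: $K$ is a normal subgroup of $G$.}

Let $x,y\in K$ and $H=\langle x,y\rangle$. Each element of $H$ has the form $x^iy^jz$ with $z\in[H,H]$.
The three factors have length $0$, by Lemma~\ref{length}(v) and Step~1. Hence $\ell\leq12\eps$ on $H$.
Using Lemma~\ref{length}(v) once more, we get $H\subseteq K$.

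\smallskip\noindent\emph{Step 3: $G/K$ is virtually abelian.}

Let $A$ be the subgroup generated by $X$. By Step~1, the group $A/K$ is abelian. We partition $\U(N)$ into
finitely many sets of diameter at most $\eps$. If $f(g)$ and $f(h)$ lie in the same set, then
$\ell(g^{-1}h)\leq4\eps$ by \eqref{basic} and Lemma~\ref{length}(ii), and so $gA=hA$.
Thus $A$ has finite index in $G$.

\smallskip
In particular, $K$ is coamenable in $G$. By Lemma~\ref{length}(ii), the trivial representation is a model on $K$.
Lemma~\ref{coamenable} and Proposition~A now give a representation $\rho$ with $\|f-\rho\|_G\leq5\eps$.
Its kernel is $K$, by Lemma~\ref{length}(i).
\end{proof}

\section{Compact connected groups}
The difficulty in this case comes from infinite products of simple Lie groups, whose ranks may be unbounded.
The use of products of conjugacy classes in Step~3 below goes back to van der Waerden \cite{vdW};
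for almost representations of Lie groups see \cite{Shtern07}. Ultrafilters on the set of simple factors also
appear in the study of abstract quotients in \cite{NS}. The facts about root systems which we use are in \cite{Bourbaki}.

\begin{proposition}\label{connected}
If $G$ is compact and connected, then $f$ is tame on $G$.
\end{proposition}
\begin{proof}
The group $G$ is a quotient of a direct product of an abelian group and a family of simply connected compact Lie
groups $S_i$ with simple Lie algebras \cite[Theorem 9.24]{HoMo}. By Lemma~\ref{quotient}, Lemma~\ref{product} and
Proposition~\ref{Kazhdan}, we may assume that $G=\prod_{i\in I}S_i$.

In $S_i$ we choose a maximal torus $T_i$, with Lie algebra $\ft_i$, Weyl group $W_i$ and set of simple roots $\Delta_i$.
We identify isomorphic factors with each other, and we make the same choices in them.
Put $T=\prod_{i\in I}T_i$ and $W=\prod_{i\in I}W_i$. For $J\subseteq I$ we view $T_J=\prod_{i\in J}T_i$ as a subgroup of $T$.

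Let $\sigma$ be a model on $T$ within $2\eps$ of $f$. It is a direct sum of $N$ possibly discontinuous characters.
Let $\Lambda$ be the set of these characters. Every $w\in W$ acts on $T$ as conjugation by an element of $G$.
By Lemma~\ref{conjugate}, the group $W$ therefore permutes $\Lambda$. The kernel $W_0$ of this action has index
at most $N!$ in $W$. If $w\in W_0$, then $\sigma$ is trivial on
\[
\{w(t)t^{-1}\mid t\in T\}=\prod_{i\in I}\exp\bigl((w_i-1)\ft_i\bigr).
\]
We call a set $J\subseteq I$ \emph{null} if $\sigma$ is trivial on $T_J$. The null sets form an ideal in the
power set of $I$. By what we just saw, $J$ is null if there are finitely many elements $w^1,\dots,w^r\in W_0$ with
\begin{equation}\label{span}
(w^1_i-1)\ft_i+\dots+(w^r_i-1)\ft_i=\ft_i\qquad\text{for all }i\in J.
\end{equation}

\smallskip\noindent\emph{Step 1: There are ultrafilters $\mathcal U_1,\dots,\mathcal U_m$ on $I$, with $m\geq0$,
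such that the null sets are precisely the sets which belong to none of them.}

Let $\gamma_i\in W_i$ be a Coxeter element. It fixes no nonzero vector of $\ft_i$. For $J\subseteq I$, let
$\gamma_J\in W$ have the entries $\gamma_i$ for $i\in J$ and $1$ elsewhere. Among any $N!+1$ pairwise disjoint subsets
of $I$ there are two, say $J$ and $J'$, with $\gamma_J^{-1}\gamma_{J'}\in W_0$. Then $J\cup J'$ is null by \eqref{span}.
So the quotient of the power set of $I$ by the ideal of null sets is a Boolean algebra in which there are at most $N!$
pairwise disjoint nonzero elements. Such an algebra is finite, and its atoms define the required ultrafilters.

\smallskip\noindent\emph{Step 2: Let $p>\max\{N,8\}$ be a prime. Then $J=\{i\in I\mid\dim\ft_i\geq p\}$ is null.}

Let $i\in J$. Then $S_i$ has type $A_{n-1}$, $B_n$, $C_n$ or $D_n$, for some $n\geq p$. Let $Z\subseteq\mathbb R^n$
be the hyperplane of vectors with coordinate sum zero. In type $A_{n-1}$ we have $\ft_i=Z$, and in the other types
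$\ft_i=\mathbb R^n$. In all cases $W_i$ contains the group $\Sym(n)$ of coordinate permutations.

For $a=1,\dots,p$, let $v_a\in\Sym(n)$ be the product of the disjoint cycles $(j,j+1,\dots,j+p-1)$ with
$j\equiv a\pmod p$ and $1\leq j\leq n-p+1$. Then $v_a^p=1$. For each $k<n$, some $v_a$ maps $k$ to $k+1$.
The difference $e_{k+1}-e_k$ of standard basis vectors then lies in $(v_a-1)\mathbb R^n=(v_a-1)Z$.
Hence $\sum_a(v_a-1)Z=Z$. In the types $B_n$, $C_n$ and $D_n$, the group $W_i$ also contains the map $\nu$ which
changes the signs of the first two coordinates, and $Z+\nu Z=\mathbb R^n$. In these types we use the
conjugates $\nu v_a\nu^{-1}$ as well.

In every case we have found $2p$ elements $w_i^1,\dots,w_i^{2p}\in W_i$ of order dividing $p$ which satisfy
\eqref{span}; some of them may be trivial. For $i\notin J$ we put $w^a_i=1$. The resulting elements $w^a\in W$ have
order dividing $p$. Since $p>N\geq|\Lambda|$, they lie in $W_0$. So $J$ is null.

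\smallskip\noindent\emph{Step 3: There are identity neighborhoods $\Omega_i\subseteq T_i$, which agree for
isomorphic factors, such that $\ell\leq20\eps$ on $\Omega=\prod_{i\in I}\Omega_i$.}

Put $d(\theta)=\diag(e^{\ii\theta},e^{-\ii\theta})\in\SU(2)$. For $\alpha\in\Delta_i$, let
$\phi_\alpha:\SU(2)\to S_i$ be the root homomorphism, so that $\phi_\alpha(d(\theta))=\alpha^\vee(e^{\ii\theta})$.
If two distinct simple roots are not adjacent in the Dynkin diagram, then the images of their root homomorphisms commute.
The diagrams are trees. We can therefore split the disjoint union of all the $\Delta_i$ into two sets $D_1$ and $D_2$,
neither of which contains two adjacent roots. The $\phi_\alpha$ combine to homomorphisms
\[
\phi_j:\SU(2)^{D_j}\to G\qquad(j=1,2).
\]
Let $g_j(\theta)\in T$ be the image under $\phi_j$ of the constant family with value $d(\theta)$. The map
$\theta\mapsto(\sigma(g_1(\theta)),\sigma(g_2(\theta)))$ is a homomorphism from $\mathbb R$ to the compact group $\U(N)^2$.
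So there are two distinct numbers in $(0,\frac\pi2)$ whose images are within $\eps$ of each other in both coordinates.
Their distance is a number $\theta\in(0,\frac\pi2)$ with $\ell(g_1(\theta))\leq\eps$ and $\ell(g_2(\theta))\leq\eps$.
We put
\[
\Omega_i=\Bigl\{\,\prod_{\alpha\in\Delta_i}\alpha^\vee(e^{\ii\psi_\alpha})\Bigm||\psi_\alpha|\leq2\theta\text{ for all }\alpha\,\Bigr\}.
\]
This is an identity neighborhood in $T_i$, because the simple coroots span $\ft_i$.

The products of two conjugates of $d(\theta)$ form a connected, conjugation invariant subset of $\SU(2)$ which
contains $1$ and $d(2\theta)$. By the intermediate value theorem for the trace, this subset contains $d(\psi)$ whenever
$|\psi|\leq2\theta$. Hence every $t\in\Omega$ is a product of two conjugates of $g_1(\theta)$ and two conjugates of
$g_2(\theta)$. Lemma~\ref{length} gives $\ell(t)\leq4\eps+16\eps$.

\smallskip\noindent\emph{Step 4: $f$ is tame on $G$.}

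There are only finitely many isomorphism types of factors of rank less than $p$. By Steps 1 and~2, there is for each
$k=1,\dots,m$ a compact Lie group $C_k$ with $\{i\mid S_i=C_k\}\in\mathcal U_k$. We define a homomorphism
\[
\beta:G\to C_1\times\dots\times C_m,\qquad\beta(g)=\bigl(\lim\nolimits_{\mathcal U_1}g_i,\dots,\lim\nolimits_{\mathcal U_m}g_i\bigr).
\]
Every element of $S_i$ is conjugate into $T_i$. So there is an open ball $V_i$ around $1$, for a bi-invariant metric
on $S_i$, whose elements are all conjugate into $\Omega_i$. We choose the same ball in isomorphic factors, and
we let $V\subseteq C_1\times\dots\times C_m$ be the product of the corresponding balls.

Suppose that $\beta(g)\in V$. Then $J=\{i\in I\mid g_i\notin V_i\}$ belongs to none of the $\mathcal U_k$, so it is null.
The element $g$ is conjugate to a product $t't$ with $t'\in T_J$ and $t\in\Omega$. Therefore
\[
\ell(g)=\|\sigma(t't)-1\|=\|\sigma(t)-1\|=\ell(t)\leq20\eps\leq\tfrac3{100},
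\]
and Lemma~\ref{Bohr} applies.
\end{proof}

\section{The proofs of Theorem C and Corollary D}
We write $L^\circ$ for the identity component of a topological group $L$. The structure theory that we need
is collected in the next lemma.

\begin{lemma}\label{structure}
An amenable locally compact group $G$ has a coamenable subgroup of the form $L=RM$, where $R$ is a solvable normal
subgroup of $L$ and $M$ is a compact subgroup.
\end{lemma}
\begin{proof}
By van Dantzig's Theorem, $G/G^\circ$ has a compact open subgroup. Let $L$ be its preimage in $G$.
Bounded functions on $G/L$ lift to bounded continuous functions on $G$. So a left invariant mean on $G$ shows that
$L$ is coamenable.

The group $L$ is amenable and $L/L^\circ$ is compact. Hence the radical $R$ of $L$, which is a closed connected
solvable normal subgroup, has compact quotient $L/R$ \cite[3.7 and 3.8]{Paterson}.
There is a compact normal subgroup $C\subseteq L$ such that $L/C$ is a Lie group with finitely many
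components \cite[4.6]{MZ}. In such a Lie group, a maximal compact subgroup maps onto a maximal compact subgroup
of the quotient by any closed connected normal subgroup \cite[XV, Theorem 3.7]{Hochschild}.
We apply this to $RC/C$. If $M/C$ is a maximal compact subgroup of $L/C$, then $M$ is compact and $L=RM$.
\end{proof}

\begin{TheoremC}
Let $G$ be an amenable locally compact group, for instance a compact group, and let $f:G\to\U(N)$ be an
$\eps$-representation, with $\eps\leq\eps_0$. Then there is a representation $\rho:G\to\U(N)$ with
$\|f-\rho\|_G\leq5\eps$.
\end{TheoremC}
\begin{proof}
Let $L=RM$ be as in Lemma~\ref{structure}. By Lee's Supplement Theorem \cite{Lee}, \cite[Theorem 9.41]{HoMo},
there is a profinite subgroup $P\subseteq M$ with $M=M^\circ P$. The map $f$ is tame on $P$ by Theorem~B,
on $M^\circ$ by Proposition~\ref{connected}, and on $R$ by Proposition~\ref{Kazhdan}.
Lemma~\ref{product} shows first that $f$ is tame on $M$, and then that it is tame on $L$.
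By Lemma~\ref{coamenable} it is tame on $G$. The bound $5\eps$ comes from Proposition~A.
\end{proof}

\begin{CorollaryD}
Every homogeneous quasimorphism on an amenable locally compact group $G$ is a homomorphism.
Hence stable commutator length vanishes on $[G,G]$.
\end{CorollaryD}
\begin{proof}
Let $\varphi$ be a homogeneous quasimorphism. For all sufficiently small $t>0$, the map $f_t=e^{\ii t\varphi}$
is an $\eps_0$-representation. By Theorem~C it is within $5\eps_0$ of a character $\rho_t$. On each cyclic subgroup,
$f_t$ is itself a character, and so $f_t=\rho_t$ by Lemma~\ref{rigid}(ii). Thus
$t(\varphi(gh)-\varphi(g)-\varphi(h))\in2\pi\mathbb Z$ for all small $t>0$, which forces
$\varphi(gh)=\varphi(g)+\varphi(h)$. The second claim follows from Bavard's Duality Theorem \cite{Bavard}.
\end{proof}

\section{Some remarks on infinite dimensions}
To prove Proposition~E, we induce an almost character from a subgroup, as in \cite{BOT}. The resulting Hilbert space
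is separable if the subgroup has countable index. We find such a subgroup by means of a valuation,
a method due to Kallman \cite{Kallman} and Thomas \cite{Thomas}.

\begin{lemma}\label{retract}
Let $G$ be $\Or(n)$ or $\SO(n)$, with $n\geq3$. Then $G$ has a subgroup $L$ of countable index which admits a
retraction $r:L\to F$ onto a free subgroup $F$ of rank two.
\end{lemma}
\begin{proof}
Let $k$ be an algebraic closure of $\mathbb Q$. The field $\mathbb P=\bigcup_mk((t^{1/m}))$ of Puiseux series
is algebraically closed, of characteristic $0$ and of cardinality $2^{\aleph_0}$. So it is isomorphic to $\mathbb C$,
and we may view $G$ as a subgroup of $\GL_n(\mathbb P)$. Let $\mathcal O=\bigcup_mk[[t^{1/m}]]$.
In the valuation topology, the subgroup $\GL_n(\mathcal O)$ is open, and the countable subfield $\bigcup_mk(t^{1/m})$
is dense in $\mathbb P$. Hence $\GL_n(\mathcal O)$ has countable index in $\GL_n(\mathbb P)$, and
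$L_0=G\cap\GL_n(\mathcal O)$ has countable index in $G$.

Setting $t=0$ gives a homomorphism $r$ from $L_0$ to the countable group $\GL_n(k)$. The group $G$ has a free subgroup
$F$ of rank two which consists of rational matrices \cite{Sw}. Then $F\subseteq L_0$, and $r$ is the identity on $F$.
We take $L=r^{-1}(F)$.
\end{proof}

\begin{PropositionE}
Let $G$ be $\Or(n)$ or $\SO(n)$, with $n\geq3$. For every $\eps>0$ there is an $\eps$-representation
$f:G\to\U(\mathcal H)$ on a separable Hilbert space $\mathcal H$ such that $\|f-\rho\|_G>\frac12$ for every
representation $\rho:G\to\U(\mathcal H)$.
\end{PropositionE}
\begin{proof}
Let $r:L\to F$ be as in Lemma~\ref{retract}, and let $\{a,b\}$ be a basis of $F$. We use one of Rolli's quasimorphisms
\cite{Rolli}. For a word $w=x_1^{n_1}\cdots x_m^{n_m}$ with $x_j\in\{a,b\}$, $x_j\neq x_{j+1}$ and $n_j\neq0$, we put
$\varphi(w)=\sum_j\sign(n_j)$. In a product of two such words, syllables which cancel contribute opposite signs,
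and at most one pair of syllables merges. Hence $|\varphi(vw)-\varphi(v)-\varphi(w)|\leq3$.
We choose an integer $q\geq1$ with $\frac{3\pi}{2q}\leq\eps$. Then
\[
\chi:L\to\U(1),\qquad\chi(h)=\exp\Bigl(\frac{\pi\ii}{2q}\,\varphi(r(h))\Bigr)
\]
is an $\eps$-representation. The element $z=(ababa^{-2}b^{-2})^q$ lies in $[F,F]$. It has $\varphi(z)=2q$,
and so $\chi(z)=-1$.

Let $\mathcal H$ have an orthonormal basis $(e_x)_{x\in G/L}$. Let $s:G/L\to G$ be a section with $s(L)=1$, and put
\[
f(g)e_x=\chi\bigl(s(gx)^{-1}g\,s(x)\bigr)\,e_{gx}.
\]
Then $f$ is an $\eps$-representation. The vector $\xi=e_L$ satisfies $f(h)\xi=\chi(h)\xi$ for $h\in L$.

Assume that $\rho$ is a representation with $\|f-\rho\|_G\leq\frac12$. Then
$|\langle\rho(h)\xi,\xi\rangle|\geq\frac78$ for all $h\in L$. In the space of Hilbert--Schmidt operators on $\mathcal H$,
we form the closed convex hull of the orthogonal projections onto the lines $\mathbb C\rho(h)\xi$, for $h\in L$.
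Let $Q$ be its unique element of smallest norm. Then $Q$ is positive, it commutes with $\rho(L)$, and
\[
\tr Q\leq1,\qquad\langle Q\xi,\xi\rangle\geq\tfrac{49}{64}.
\]
So the largest eigenvalue of $Q$ is simple, and all other eigenvalues are at most $\frac{15}{64}$.
Let $\zeta$ be a unit eigenvector for the largest eigenvalue. From
$\langle Q\xi,\xi\rangle\leq|\langle\xi,\zeta\rangle|^2+\frac{15}{64}$ we get $|\langle\xi,\zeta\rangle|>\frac12$.
The line $\mathbb C\zeta$ is invariant under $\rho(L)$, and $z\in[L,L]$. Hence $\rho(z)\zeta=\zeta$, and
\[
\|\rho(z)-f(z)\|\geq|\langle\rho(z)\xi,\zeta\rangle-\langle f(z)\xi,\zeta\rangle|=2|\langle\xi,\zeta\rangle|>1.
\]
This contradicts our assumption on $\rho$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bavard} C. Bavard, \emph{Longueur stable des commutateurs}, Enseign. Math. (2) 37 (1991), 109--150.

\bibitem{Bourbaki} N. Bourbaki, \emph{Lie groups and Lie algebras}, Chapters 4--6 and 7--9, Springer, Berlin, 2002 and 2005.

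\bibitem{BOT} M. Burger, N. Ozawa and A. Thom, \emph{On Ulam stability}, Israel J. Math. 193 (2013), 109--129.

\bibitem{CF} P.-E. Caprace and K. Fujiwara, \emph{Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups},
Geom. Funct. Anal. 19 (2010), 1296--1319.

\bibitem{FFR} F. Fournier-Facio and B. Rangarajan, \emph{Ulam stability of lamplighters and Thompson groups},
Math. Ann. 389 (2024), 2469--2497.

\bibitem{GLMR} L. Glebsky, A. Lubotzky, N. Monod and B. Rangarajan, \emph{Asymptotic cohomology and uniform stability
for lattices in semisimple groups}, arXiv:2301.00476.

\bibitem{GKR} K. Grove, H. Karcher and E. A. Ruh, \emph{Jacobi fields and Finsler metrics on compact Lie groups with an
application to differentiable pinching problems}, Math. Ann. 211 (1974), 7--21.

\bibitem{HK} P. de la Harpe and M. Karoubi, \emph{Repr\'esentations approch\'ees d'un groupe dans une alg\`ebre de Banach},
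Manuscripta Math. 22 (1977), 293--310.

\bibitem{Hochschild} G. Hochschild, \emph{The structure of Lie groups}, Holden-Day, San Francisco, 1965.

\bibitem{HoMo} K. H. Hofmann and S. A. Morris, \emph{The structure of compact groups}, third edition, De Gruyter, Berlin, 2013.

\bibitem{Kallman} R. R. Kallman, \emph{Every reasonably sized matrix group is a subgroup of $S_\infty$},
Fund. Math. 164 (2000), 35--40.

\bibitem{Kazhdan} D. Kazhdan, \emph{On $\eps$-representations}, Israel J. Math. 43 (1982), 315--323.

\bibitem{Lee} D. H. Lee, \emph{Supplements for the identity component in locally compact groups}, Math. Z. 104 (1968), 28--49.

\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, New York, 1955.

\bibitem{NST} N. Nikolov, J. Schneider and A. Thom, \emph{Some remarks on finitarily approximable groups},
J. \'Ec. polytech. Math. 5 (2018), 239--258.

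\bibitem{NS} N. Nikolov and D. Segal, \emph{Generators and commutators in finite groups; abstract quotients of compact groups},
Invent. Math. 190 (2012), 513--602.

\bibitem{Paterson} A. L. T. Paterson, \emph{Amenability}, Math. Surveys Monogr. 29, Amer. Math. Soc., Providence, 1988.

\bibitem{Rolli} P. Rolli, \emph{Quasi-morphisms on free groups}, arXiv:0911.4234.

\bibitem{Shtern07} A. I. Shtern, \emph{Kazhdan--Milman problem for semisimple compact Lie groups},
Russian Math. Surveys 62 (2007), 113--174.

\bibitem{Shtern09} A. I. Shtern, \emph{Finite-dimensional quasirepresentations of connected Lie groups and Mishchenko's conjecture},
J. Math. Sci. 159 (2009), 653--751.

\bibitem{Shtern17} A. I. Shtern, \emph{Locally bounded finally precontinuous finite-dimensional quasirepresentations of
connected locally compact groups}, Sb. Math. 208 (2017), 1557--1576.

\bibitem{Sw} S. \'Swierczkowski, \emph{A class of free rotation groups}, Indag. Math. (N.S.) 5 (1994), 221--226.

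\bibitem{Thomas} S. Thomas, \emph{Infinite products of finite simple groups II}, J. Group Theory 2 (1999), 401--434.

\bibitem{vdW} B. L. van der Waerden, \emph{Stetigkeitss\"atze f\"ur halbeinfache Liesche Gruppen}, Math. Z. 36 (1933), 780--786.

\end{thebibliography}

\end{document}
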